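\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Supp}{\operatorname{Supp}}

\title[Rational curves with one pole]{Rational Curves with One Pole\\ and the Closing of Analytic Discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth complex quasi-projective variety is covered by images of the affine line if and only if its logarithmic canonical bundle is not pseudoeffective. Equivalently, if the envelope of the disc functional of this bundle is $-\infty$, then it is already $-\infty$ along rational curves with one pole. We prove the corresponding existence theorem for orbifolds and deduce that the smooth locus of every Fano variety with klt singularities is rationally connected.
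\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Let $X$ be a complex projective manifold, $D$ a divisor in $X$, and $Y=X\setminus D$. A curve in $X$ has a \emph{pole} wherever it meets $D$. A rational curve with at most one pole is given by a nonconstant polynomial map $\C\to Y$, and $Y$ is called $\A^1$-uniruled if such a curve passes through a general point. These curves are to $Y$ what lines are to affine space. When $D$ is empty, they pass through a general point precisely when the canonical bundle $K_X$ is not pseudoeffective, by the theorems of Miyaoka and Mori \cite{MM} and Boucksom, Demailly, P\u aun, and Peternell \cite{BDPP}.

Curves with one pole also underlie the theory of disc functionals on affine space. L\'arusson and Sigurdsson \cite{LS} expressed the Siciak-Zahariuta extremal function of a domain in $\C^n$ as the envelope of a functional that counts the poles of an analytic disc. Their proof starts from discs cut out of lines and assembles them, by Poletsky's method \cite{P}, into discs with many poles. They asked whether discs with one simple pole suffice. Envelope formulas were later extended to quasi-plurisubharmonic functions \cite{Ma}, and Li, Sun, Wang, and Zhou \cite{LSWZ} have recently used one to reprove Ou's uniruledness theorem for compact K\"ahler manifolds.

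For the Siciak-Zahariuta function, one simple pole does not suffice, as we show by an example. On a general quasi-projective manifold there is a more basic question, namely whether any curves exist that can take the place of the lines. Theorem 1 produces them whenever $K_X+D$ is not pseudoeffective, and does the same for orbifolds. Theorem 2 restates this in terms of discs: for the functional of $K_X+D$, curves with one pole do detect whether the envelope is $-\infty$. Theorem 3 shows that two general points of a Fano variety with klt singularities lie on a complete rational curve that avoids the singular locus.

These statements are known as conjectures of Keel and McKernan \cite{KeM} and, for orbifolds, of Campana \cite{Cam}. Keel and McKernan settled the logarithmic and singular cases for surfaces, completing work of Miyanishi and Tsunoda, by a long classification argument. In higher dimensions, special classes are treated in \cite{CZ, CLT}. Lu and Zhang \cite{LZ} find a curve with one pole in some stratum of $(X,D)$ when $K_X+D$ is not nef. Fano varieties with klt singularities are rationally connected by curves that may meet the singular locus \cite{Z}, and their smooth loci contain free curves of higher genus \cite{JLR}. We know of no earlier proof of Theorem 1 or Theorem 3 in general.

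The paper is organized around one difficulty. Bend-and-break yields a rational curve that may have many poles. That curve is, however, the limit of a family of discs without poles, and we keep the discs. The first main idea is that such a family can be closed up to a polynomial curve, provided the limit passes through the generic point of $X$. As in Poletsky's method, we let the parameters of a family of discs depend on the disc variable. This needs characteristic zero, whereas bend-and-break needs characteristic $p$. The second main idea is to carry the discs from one to the other by a finite-dimensional model. After proving Theorem 1, we turn to envelopes. Finally, we use the closing argument again to move curves off singularities.

\section*{Admissible discs and the first existence theorem}

\noindent
Let $X\subset\PP^N$ be an irreducible complex projective variety of dimension $n\geq1$. A property holds at a \emph{general} point if it holds on a nonempty Zariski open set. A \emph{boundary} on $X$ is a finite list of proper closed subschemes $D_i$, $i\geq 1$, with homogeneous ideals $I_i\subset\C[z_0,\dots,z_N]$ and multiplicities $m_i\in\{2,3,\dots,\infty\}$. We always add the ideal $I_0=(z_0,\dots,z_N)$ with $m_0=\infty$. By an $\infty$-th power we mean $1$.

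If $F$ is a vector of $N+1$ elements of a ring, then $I_i(F)$ denotes the ideal generated by the values at $F$ of the elements of $I_i$. We write $[F]$ for the associated point of, or map to, $\PP^N$.

A \emph{polynomial curve} is a nonzero vector $g$ of $N+1$ polynomials in $y$ satisfying the equations of $X$. Its degree is the largest degree of a component, and it is \emph{nonconstant} if $[g]$ is. It is \emph{admissible} if each $I_i(g)$ is generated by a monic polynomial that is an $m_i$-th power. Then $[g]:\A^1\to X$ avoids the $D_i$ with $m_i=\infty$ and meets each of the others with multiplicities divisible by $m_i$. Nothing is required at $y=\infty$.

\begin{theorem}
Let $X$ be smooth, let the $D_i$ be distinct prime divisors, and set $\Delta=\sum(1-1/m_i)D_i$. If $K_X+\Delta$ is not pseudoeffective, then a general point of $X$ lies on a nonconstant admissible polynomial curve. If $C$ is an irreducible curve moving in a family that covers $X$, and $(K_X+\Delta)\cdot C<0$, then the polynomial curve may be taken to have degree at most
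\[
\frac{2n\deg C}{-(K_X+\Delta)\cdot C}.
\]
\end{theorem}

\noindent
{\bf Remarks. 1.} By \cite[Theorem 0.2]{BDPP}, such a curve $C$ exists if and only if $K_X+\Delta$ is not pseudoeffective. Normal crossings are not assumed.

{\bf 2.} If every $m_i$ is infinite, the theorem says that $X\setminus\bigcup D_i$ is $\A^1$-uniruled. We do not address the nonvanishing problem of whether logarithmic Kodaira dimension $-\infty$ implies our hypothesis.

{\bf 3.} If every $m_i$ is finite, we may substitute $y^m$ for $y$, where $m=\prod m_i$, to obtain divisibility at infinity too. Thus $X$ is covered by orbifold rational curves in Campana's stronger, divisible sense. For $\PP^1$ with three points of multiplicities $2,3,5$, the degree bound is $60$, the degree of Klein's icosahedral map.

\medskip
Our discs are analytic discs over a field of Laurent series. Let $k$ be an algebraically closed field over which $X$ and the boundary are defined. Set $R=k[y][[t]]$ and $R_t=R[1/t]$, and let $v$ be the $t$-adic valuation on an algebraic closure $\Omega$ of $k((t))$. Then $R_t$ is the ring of analytic functions on the closed unit disc $\{a\in\Omega:v(a)\geq0\}$. An element of $R$ is a unit if and only if its reduction modulo $t$ is a nonzero constant.

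We use the Weierstrass theorems \cite[5.2]{BGR}. An element of $R$ with nonzero reduction of degree $\delta$ is a unit times a monic polynomial of degree $\delta$ in $k[[t]][y]$. One can divide in $R$ by such a polynomial, with a unique remainder. Every nonzero ideal of $R_t$ has a unique monic generator in $k[[t]][y]$. A finite extension of $k((t))$ is again a field of Laurent series over $k$, and we pass to such extensions without changing notation.

A \emph{disc} over $k$ is a vector $F\in R^{N+1}$ that satisfies the equations of $X$ and has nonzero \emph{reduction} $P=F\bmod t$. It is \emph{admissible} if each $I_i(F)R_t$ is nonzero and its monic generator is an $m_i$-th power in $\Omega[y]$. In characteristic zero, the generator is then an $m_i$-th power in $R_t$. The reduction of an admissible disc need not be admissible: the disc $(1,y,t)$ avoids the point $[1:0:0]$, but its reduction does not.

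Let $\K$ be an algebraic closure of the function field $\C(X)$, and let $x\in X(\K)$ be the generic point. In the next result, $X$ may be singular and the boundary is arbitrary.

\begin{proposition}
Let $F$ be an admissible disc over $\K$ whose reduction $P$ is nonconstant of degree $e$, with $P(0)\ne0$ and $[P(0)]=x$. Then a general point of $X$ lies on a nonconstant admissible complex polynomial curve $g$ of degree $e$. If $[P](\infty)$ lies outside all the $D_i$, then $g$ may be chosen with the same property.
\end{proposition}

\begin{proof}
Set $w=1/y$ and $\Lambda=\K((w))$. We work in $\Lambda[[t]]$ and its subrings
\[
R_+=\K[y][[t]],\qquad R_-=\K[[w]][[t]].
\]
Choose a transcendence basis $\xi=(\xi_1,\dots,\xi_n)$ of $\C(X)$. The derivations $\partial/\partial\xi_j$ extend to commuting derivations $\partial_j$ of $\K$, which we let act on $\Lambda[[t]]$ coefficientwise. For $\tau\in(t\Lambda[[t]])^n$, define
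\[
\sigma_\tau(a)=\sum_{\alpha}\frac{\partial^\alpha a}{\alpha!}\,\tau^\alpha,\qquad a\in\Lambda[[t]].
\]
By the Leibniz rule, $\sigma_\tau$ is a $\C$-algebra endomorphism. It fixes $y$, $w$, and $t$, and is the identity modulo $t$, so it is injective. It preserves $R_+$ or $R_-$ if the components of $\tau$ lie in that ring.

Since $[P(0)]=x$, the point $[P]\in X(\Lambda)$ lies over the generic point of $X$. Hence $[F]$ and $[P]$, viewed as points with values in the local ring $\Lambda[[t]]$, are given by homomorphisms $F^*,P^*:\C(X)\to\Lambda[[t]]$ that agree modulo $t$. The matrix $M=(\partial_jP^*\xi_i)$ has entries in $\K(y)$ and is the identity at $y=0$. It is therefore invertible over $\Lambda$.

We claim that there are $\tau_\pm\in(tR_\pm)^n$ with
\begin{equation}
\sigma_{\tau_+}(F^*\xi)=\sigma_{\tau_-}(P^*\xi).
\end{equation}
Write $\tau_\pm=\sum_{l\geq1}\tau_{\pm,l}t^l$. The equation holds modulo $t$. For $l\geq 1$, its coefficient of $t^l$ says that $M(\tau_{+,l}-\tau_{-,l})$ equals a vector in $\Lambda^n$ determined by the earlier coefficients. Since $\Lambda=\K[y]+\K[[w]]$, we can solve these equations one after another.

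Write $\sigma_\pm=\sigma_{\tau_\pm}$. The homomorphisms $\sigma_+F^*$ and $\sigma_-P^*$ agree modulo $t$ and, by (1), on $\C(\xi)$. As $\C(X)$ is separable over $\C(\xi)$, they are equal by the uniqueness in Hensel's lemma. Hence $\sigma_+(F)=\lambda\sigma_-(P)$ for some $\lambda\in1+t\Lambda[[t]]$. Splitting the coefficients of $\log\lambda$, we write $\lambda=\lambda_-/\lambda_+$ with $\lambda_\pm\in1+tR_\pm$. The vector
\[
\Phi=\lambda_+\sigma_+(F)=\lambda_-\sigma_-(P)
\]
has components in $R_+\cap y^eR_-$, so they are polynomials in $y$ of degree at most $e$ over $\K[[t]]$. Also, $\Phi$ satisfies the equations of $X$ and reduces to $P$. Thus $\Phi$ is a nonconstant polynomial curve of degree $e$ over $\Omega$.

To see that it is admissible, note first that $I_i(\Phi)R_t$ is generated by $\sigma_+(I_i(F))$, because $I_i$ is homogeneous and defined over $\C$. So it is generated by a nonzero $m_i$-th power. This gives the required multiplicities at the points $a$ with $v(a)\geq0$. Next, $I_i(w^eP)$ is nonzero, since $[P(0)]=x$, so it generates an ideal $(w^{\mu_i})$ in $\K[[w]]$. Applying $\sigma_-$, we get
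\[
I_i(w^e\Phi)R_-=w^{\mu_i}R_-.
\]
Elements of $R_-$ can be evaluated at $w=1/a$ when $v(a)<0$, so $I_i(\Phi)$ has no zero at such a point $a$. If $\mu_i=0$, then $[\Phi](\infty)\notin D_i$ as well.

Finally, the points $[g(0)]$, for curves $g$ with the asserted properties, form a constructible subset of $X$. It contains the $\Omega$-point $[\Phi(0)]$, which specializes to $x$ and hence lies over the generic point. So it contains a nonempty open set.
\end{proof}

\section*{Discs of bounded degree in positive characteristic}

\noindent
The next proof follows Miyaoka and Mori \cite{MM}, with contact conditions as in \cite{KeM}. We use Newton polygons because we must bound the degree of the whole reduction of a disc, including the common zeros of its components.

\begin{proposition}
Let $k$ be algebraically closed of characteristic $p>0$. Let $X\subset\PP^N_k$ be smooth of dimension $n$, with a boundary consisting of divisors, and define $\Delta$ as in Theorem 1. Let $W$ be a homogeneous polynomial vanishing on every $D_i$. Suppose $f:C\to X$ is a map of degree $h$ from a smooth projective curve such that $W\circ f\neq0$, the divisor $f^*D_i$ is divisible by $m_i$ whenever $m_i<\infty$, and $\kappa=-(K_X+\Delta)\cdot f>0$. Then there is an admissible disc over $k$ whose reduction $P$ is nonconstant, with $W(P)\neq0$ and $\deg P\leq 2nh/\kappa$.
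\end{proposition}

\begin{proof}
Precompose $f$ with the $r$-th Frobenius morphism to get $f_r:C_r\to X$, where $C_r$ has the same genus $\gamma$ as $C$. Let $b$ be the largest integer with
\[
p^r\kappa+n(1-\gamma)-nb\geq1.
\]
Then $2p^rh/b\to2nh/\kappa$ as $r\to\infty$. Fix $r$ so large that $b\geq1$ and every integer not exceeding $2p^rh/b$ is at most $2nh/\kappa$. Choose distinct points $c_1,\dots,c_b\in C_r$ whose images $x_j=f_r(c_j)$ lie outside $\{W=0\}$.

The scheme of maps $f':C_r\to X$ with $f'(c_j)=x_j$ for all $j$ has dimension at least $-K_X\cdot f_r+n(1-\gamma)-nb$ at $f_r$ \cite[II.1.7]{Ko1}. For each finite $m_i$, take its product with the space of effective divisors $Z_i$ on $C_r$ of degree $(D_i\cdot f_r)/m_i$, and require the pullback by $f'$ of the equation of $D_i$ to vanish on $m_iZ_i$. For infinite $m_i$, require it to vanish on $f_r^*D_i$. Each requirement consists of $D_i\cdot f_r$ equations, so the resulting scheme has dimension at least $1$ at $f_r$. Since $f'(c_1)\notin D_i$, comparison of degrees shows that $f'^*D_i$ equals $m_iZ_i$ or $f_r^*D_i$ respectively. In particular, $f'$ determines $Z_i$. We thus have a nonconstant family of such maps over a smooth curve $B^\circ$. Let $B$ be its smooth completion.

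The family is given by a vector $F$ of sections of a line bundle $\mathcal L$ on $C_r\times B$ with finitely many common zeros, none over $B^\circ$. The degree of $\mathcal L$ is $p^rh$ along $C_r$ and some $a>0$ along $B$. By the Hodge index theorem,
\begin{equation}
\mathcal L^2\leq2ap^rh.
\end{equation}
On $\{c_j\}\times B$, the map $[F]$ is constant, so $F$ has exactly $a$ zeros there, counted with multiplicity.

At one such zero, take local coordinates $y$ on $C_r$ and $t$ on $B$, and write $F=\sum A_ly^l$ with $A_l\in k[[t]]^{N+1}$. The valuation of a vector will mean the least valuation of a component. Since the zero is isolated, $A_0\neq0$ and some $A_l$ has valuation $0$. For a general linear form $\ell$, the Weierstrass polynomial of $\ell(F)$ has roots whose valuations $s_\alpha>0$ are given by the Newton polygon of the points $(l,v(A_l))$. Let $\nu(s)$ be the number of $\alpha$ with $s_\alpha\geq s$. Then
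\[
\int_0^\infty\nu(s)\,ds=\sum_\alpha s_\alpha=v(A_0).
\]
For two general linear forms $\ell$ and $\ell'$, the curves $\ell(F)=0$ and $\ell'(F)=0$ have no common component. Their intersection multiplicity at our point is the valuation of the resultant of the two Weierstrass polynomials, so it is at least
\[
\sum_{\alpha,\beta}\min\{s_\alpha,s_\beta\}=\int_0^\infty\nu(s)^2\,ds.
\]
Summing over the zeros of $F$ on all the curves $\{c_j\}\times B$ and using (2), we get
\[
\sum\int_0^\infty\nu\,ds=ab,\qquad \sum\int_0^\infty\nu^2\,ds\leq2ap^rh.
\]
So at one of these zeros, the least positive value $e$ of $\nu$ satisfies $e\leq2p^rh/b$, and hence $e\leq2nh/\kappa$.

At that zero, let $s=\max s_\alpha$. After adjoining a root of $t$, replace $F$ by
\[
t^{-v(A_0)}F(t^sy,t).
\]
This is a disc whose reduction $P$ has degree $e$, with $P(0)\neq0$ and $[P(0)]=x_j$. It is admissible, because it parametrizes part of the generic member of our family, and because its points specialize to $c_j$, which is not in the support of $f_r^*D_i$. If $P$ is nonconstant, we are done.

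Otherwise, take coordinates with $x_j=[1:0:\dots:0]$ and write $F=(F^0,F')$. Then $F'$ reduces to zero and $F^0$ has $e\geq1$ zeros in the closed unit disc. After a finite extension and a translation, $F^0(0)=0$. Admissibility gives $F'(0)\neq0$. For $G=\sum G_ly^l$ and $s\geq0$, set $v_s(G)=\min_l(v(G_l)+ls)$. The piecewise linear function $s\mapsto v_s(F')-v_s(F^0)$ is positive at $0$ and tends to $-\infty$. Let $s$ be its first zero, which is rational.

The admissible disc $t^{-v_s(F^0)}F(t^sy,t)$ has reduction $(P^0,P')$ with both parts nonzero. Their degrees are the left derivatives at $s$ of $v_s(F^0)$ and $v_s(F')$. By the choice of $s$ and the concavity of $v_s(F^0)$, we have $\deg P'<\deg P^0\leq e$. So this reduction is nonconstant and sends $\infty$ to $x_j$, which lies outside $\{W=0\}$.
\end{proof}

\section*{A finite-dimensional model and the proof of Theorem 1}

\noindent
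The discs of Proposition 2 involve infinitely many coefficients, but only finitely many of them matter. The argument adapts Drinfeld's proof \cite{D} of the Grinberg-Kazhdan theorem on formal arcs.

Let $X$ be as in Theorem 1. Choose homogeneous polynomials $\phi=(\phi_1,\dots,\phi_{N-n})$ that vanish on $X$ and generate its ideal at the generic point. Some maximal minor of the Jacobian matrix $d\phi$ does not vanish identically on $X$. Multiplying it by a suitable form, we get a homogeneous polynomial $Q$, not identically zero on $X$, such that:
\begin{enumerate}
\item[(a)] $Q\in I_i$ for every $i\geq0$,
\item[(b)] every solution of $\phi=0$, $Q\neq0$ satisfies the equations of $X$, and
\item[(c)] $d\phi\cdot\Theta=Q\cdot\mathrm{Id}$ for some matrix $\Theta$ of polynomials.
\end{enumerate}

Fix an integer $d\geq1$. Let $\mathcal M$ be the space of pairs $(G,q)$, where $G$ is a vector of $N+1$ polynomials of degree at most $2d\deg Q$ and $q$ is a monic polynomial of degree at most $d\deg Q$. It is a finite disjoint union of affine spaces. Over an algebraically closed field, we call a pair
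\begin{itemize}
\item \emph{good} if $q$ divides $Q(G)$, $q^2$ divides $\phi(G)$, and the monic generator of $I_i(G)+(q)$ is an $m_i$-th power for each $i$;
\item \emph{special} if $\phi(G)=0$, $Q(G)$ is a nonzero constant multiple of $q$, and $G$ is nonconstant of degree at most $d$.
\end{itemize}
By Chevalley's theorem, both conditions define constructible subsets of $\mathcal M$ over any finitely generated ring containing the coefficients of our data. An \emph{arc} is a $k[[t]]$-point of $\mathcal M$ that is good over $\Omega$ and special modulo $t$.

\begin{proposition}
Let $k$ be an algebraically closed field over which the data are defined and {\rm(a)--(c)} hold. Let $P$ be a nonconstant polynomial curve over $k$ with $\deg P\leq d$ and $Q(P)\neq0$. Then $P$ is the reduction of an admissible disc if and only if there is an arc $(G,q)$ with $G\equiv P$ modulo $t$.
\end{proposition}

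\begin{proof}
Suppose $F,G\in R^{N+1}$ are congruent modulo $tq$, where $q\in k[[t]][y]$ is monic, and one of $Q(F)$, $Q(G)$ is a unit times $q$. Then so is the other. By (a), both $I_i(F)$ and $I_i(G)$ contain $q$, so they are equal. Also, $R_t/(q)=k((t))[y]/(q)$. Hence, if $G$ is polynomial in $y$, the monic generator of $I_i(F)R_t$ is that of $I_i(G)+(q)$ in $k((t))[y]$. We use this in both directions.

Let $F$ be an admissible disc with reduction $P$. Write $Q(F)$ as a unit times a monic polynomial $q$, of degree $\deg Q(P)\leq d\deg Q$. Let $\rho$ be the remainder of $(F-P)/t$ on division by $q^2$, and set $G=P+t\rho$. Then $G\equiv F$ modulo $tq^2$, so $q$ divides $Q(G)$ and $q^2$ divides $\phi(G)$ in $R$. By uniqueness of division, the same holds in $k[[t]][y]$. Thus $(G,q)$ is an arc.

Conversely, let $(G,q)$ be an arc. Since $q$ is monic and the pair is special modulo $t$, we have $Q(G)=qu$ with $u$ a unit in $R$, and $\phi(G)=tq^2\chi$ with $\chi\in R^{N-n}$. Put $F=G+tq\,\Theta(G)\eta$ with $\eta\in R^{N-n}$. By (c) and Taylor's formula,
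\[
\phi(F)=tq^2\big(\chi+u\eta+t\Psi(\eta)\big),
\]
where $\Psi$ is a polynomial map over $R$. The equation $\eta=-u^{-1}(\chi+t\Psi(\eta))$ is solved by $t$-adic iteration. Then $\phi(F)=0$ and $Q(F)\neq0$, so $F$ is a disc by (b). It is admissible by the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $C$ be as in the theorem, and let $d$ be the integer part of the stated bound. (Proposition 2, applied to a reduction modulo $p$ as below, shows that $d\geq1$.) Let $\mathcal V$ be the Zariski closure of the set of good pairs in $\mathcal M$ over $\C$, and let $\mathcal S$ be the set of special pairs. We claim that the curves $[G]$, for $(G,q)\in\mathcal V\cap\mathcal S$, sweep out a dense subset of $X$.

Suppose not. Then there is a homogeneous polynomial $W$, divisible by $Q$ and not identically zero on $X$, such that $W(G)=0$ on $\mathcal V\cap\mathcal S$. Move $C$ in its family so that it is not contained in $\{W=0\}$. Pass to a branched cover of its normalization on which the pullback of $D_i$ is divisible by $m_i$ for all finite $m_i$. This does not change the bound.

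Choose a finitely generated subring $A\subset\C$ over which all these data, including equations for $\mathcal V$, are defined. By Chevalley's theorem, after inverting one element of $A$, the following two statements hold in every geometric fibre over $A$: good pairs lie in $\mathcal V$, and $W(G)=0$ on $\mathcal V\cap\mathcal S$. We may likewise assume that (a)--(c) and the hypotheses of Proposition 2 on $X$, the boundary, and the curve hold in every fibre, with the same intersection numbers.

Let $k$ be an algebraic closure of a finite residue field of $A$. Propositions 2 and 3 give an arc over $k$ with reduction $(P,q)$, where $W(P)\neq0$. The generic point of the arc is good and hence in $\mathcal V$. So $(P,q)\in\mathcal V\cap\mathcal S$, a contradiction.

By the claim, there are a $\K$-point $(P,q)$ of $\mathcal V\cap\mathcal S$ and $a\in\K$ with $P(a)\neq0$ and $[P(a)]=x$. The good pairs form a dense constructible subset of $\mathcal V$, so there is an irreducible curve through $(P,q)$ whose general point is good, unless $(P,q)$ is good itself. Normalizing and completing this curve, or taking a constant arc, we get an arc over $\K$ with reduction $(P,q)$. By Proposition 3, $P$ is the reduction of an admissible disc over $\K$. Translate $y$ by $a$ and apply Proposition 1.
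\end{proof}

\section*{Relationship to the disc formula of L\'arusson and Sigurdsson}

\noindent
For a domain $U\subset\C^n$, Theorem 3 of \cite{LS} says that the Siciak-Zahariuta function $V_U(z)$ is the infimum of $J(f)=-\sum\log|\zeta|$ over complex analytic discs $f$ in $\PP^n$ with centre $z$ and boundary in $U$. The sum is over the poles of $f$, with multiplicities. For convex $U$, one simple pole is enough by a theorem of Lempert. This fails for
\[
U=\{z\in\C^2:|z_1|<1,\ |z_2-z_1^2|<1/36\}.
\]
Indeed, restriction to the parabola $z_2=z_1^2$ gives $V_U(2,4)\leq\log4$. A disc centred at $(2,4)$ with boundary in $U$ must have a pole. If it has just one, which is simple, then after a M\"obius transformation it is a map $g$ on $|\zeta|\geq1$ with $g(\zeta)=O(|\zeta|)$ and $g(r)=(2,4)$, where $\log r=J(f)$. Write $g_1=\alpha\zeta+O(1)$. The maximum principle for $(g_2-g_1^2)/\zeta^2$ gives $|\alpha|\leq1/6$, and then $|g_1-\alpha\zeta|\leq7/6$. Hence $r\geq5$.

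The situation is better for the logarithmic canonical bundle. Let $D$ be a simple normal crossing divisor in a projective manifold $X$, and $Y=X\setminus D$. Give $L=K_X+D$ a smooth hermitian metric with Chern form $\theta$. For a holomorphic map $f$ from a neighbourhood of the closed complex unit disc into $Y$, define
\[
H(f)=-\int_{|\zeta|<1}\log|\zeta|\,f^*\theta.
\]
The envelope $EH(z)$ is the infimum of $H(f)$ over all such $f$ with $f(0)=z$.

\begin{theorem}
The following are equivalent.
\begin{enumerate}
\item[(i)] The envelope $EH$ is identically $-\infty$ on $Y$.
\item[(ii)] The bundle $K_X+D$ is not pseudoeffective.
\item[(iii)] The manifold $Y$ is $\A^1$-uniruled.
\item[(iv)] For a general $z\in Y$, there is a polynomial map $g:\C\to Y$ with $g(0)=z$ such that $H(g(r\,\cdot))\to-\infty$ as $r\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
The equivalence of (i) and (ii) is a known kind of argument \cite{LS, Ma, LSWZ}. Let $\pi:Z\to Y$ be the complement of the zero section in the dual of $L|Y$, and let $\varphi$ be the logarithm of the norm on $Z$. Every disc $f$ lifts to a disc $\tilde f$ in $Z$ with any prescribed centre above $f(0)$. By the Riesz formula, the mean of $\varphi\circ\tilde f$ over the unit circle is $\varphi(\tilde f(0))+H(f)$. The Poletsky-Rosay theorem \cite{P, R} says that the infimum of these means is the largest plurisubharmonic minorant of $\varphi$. So $EH$ is the largest nonpositive $\theta$-plurisubharmonic function on $Y$, or is identically $-\infty$ if there is none. Such functions extend across $D$, so they exist if and only if $L$ is pseudoeffective.

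Theorem 1 shows that (ii) implies (iii). Assume (iii). There are a smooth variety $T$ of dimension $n-1$ and a dominant morphism $T\times\PP^1\to X$ under which the preimage of $D$ lies in $T\times\{\infty\}$. Logarithmic $n$-forms pull back to logarithmic $n$-forms. So the pullback of $L$ maps nontrivially to $K_{T\times\PP^1}+T\times\{\infty\}$, and $L\cdot g\leq-1$ for a general member $g$ of the family. Since $H(g(r\,\cdot))=(L\cdot g)\log r+O(1)$, we get (iv). Finally, (iv) gives $EH=-\infty$ on an open set, and hence (i).
\end{proof}

\section*{Rational curves in the smooth locus}

\noindent
From now on, a \emph{pair} $(X,\Delta)$ consists of a normal complex projective variety of positive dimension and a divisor $\Delta=\sum(1-1/m_i)D_i$ with all $m_i$ finite. We use the terms klt, plt, and dlt as in \cite{KM}. Let $X^\circ$ be the open set where $X$ and $\Supp\Delta$ are smooth. A \emph{$\Delta$-rational curve} is a nonconstant map $f:\PP^1\to X^\circ$, with image not contained in $\Supp\Delta$, such that each $f^*D_i$ is divisible by $m_i$. We call the pair \emph{covered} if a general point lies on such a curve.

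By an orbifold we mean a smooth separated Deligne-Mumford stack of finite type with trivial generic stabilizer. Taking the $m_i$-th root of each $D_i$ over $X^\circ$ gives the \emph{orbifold of the pair}. The $\Delta$-rational curves are the nonconstant maps from $\PP^1$ to it that do not lie over $\Supp\Delta$ \cite{Cad}.

Maps from $\PP^1$ to an orbifold form a stack locally of finite type \cite{O}, with countably many components and the usual deformation theory. A map is \emph{free} if it pulls the tangent bundle back to a globally generated bundle. The following facts have the same proofs as for manifolds \cite[II.3, II.7.6]{Ko1}.
\begin{enumerate}
\item[(F1)] A general member of a family that sweeps out a dense set is free.
\item[(F2)] The space of maps and its evaluation maps are smooth at a free map. A general deformation of a free map avoids any given closed set of codimension at least $2$.
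\item[(F3)] The union of two free curves joined at a point deforms to a free curve.
\end{enumerate}
In particular, being covered is invariant under birational maps that are isomorphisms in codimension $1$.

If $X$ is smooth and $\Delta$ has simple normal crossing support, then the roots define an orbifold over all of $X$. So by Theorem 1, Remark 3, (F1), and (F2), the pair is covered if $K_X+\Delta$ is not pseudoeffective. The following result lets us pass from a resolution down to a singular variety.

\begin{lemma}
Suppose that all klt pairs of dimension less than $n$ with $-(K+\Delta)$ ample are covered. Let $(Y,\Delta)$ be a $\Q$-factorial pair of dimension $n$, and let $E$ be a prime divisor such that $(Y,E+\Delta)$ is plt. Let $c:Y\to Y^+$ be a $(K_Y+E+\Delta)$-negative extremal contraction with exceptional divisor $E$. Then there is an integer $k\geq1$ with the following property. If $(Y,\Delta+(1-1/m)E)$ is covered for some multiple $m$ of $k$, then $(Y^+,c_*\Delta)$ is covered.
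\end{lemma}

We first deduce our last theorem from it.

\begin{theorem}
Let $(X,\Delta)$ be a klt pair.
\begin{enumerate}
\item[(i)] If $K_X+\Delta$ is not pseudoeffective, then the pair is covered.
\item[(ii)] If $-(K_X+\Delta)$ is ample, then two general points of $X$ lie on a $\Delta$-rational curve.
\end{enumerate}
In particular, the smooth locus of a Fano variety with klt singularities is rationally connected.
\end{theorem}

\begin{proof}
We prove (i) by induction on $n=\dim X$. Let $\mu:Y_0\to X$ be a log resolution with exceptional prime divisors $E_1,\dots,E_r$. Let $D$ be their sum plus the strict transform of $\Delta$. Then $K_{Y_0}+D=\mu^*(K_X+\Delta)+G$, where $G$ is a combination of the $E_j$ with all coefficients positive. For small $\epsilon>0$, the divisor $D-\epsilon G$ is a klt boundary, and $K_{Y_0}+D-\epsilon G$ is numerically equivalent to $(1-\epsilon)G$ over $X$.

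By \cite{BCHM}, there is a terminating minimal model program over $X$ for this boundary. By the negativity lemma, it contracts precisely the $E_j$, so its last model is isomorphic to $X$ in codimension $1$. Every step is $(K+D)$-negative, so every model is $\Q$-factorial and dlt for the transform of $D$ \cite[3.44]{KM}. Number the $E_j$ in the order of their contraction. Choose $m_*\geq2$ so that, for each $j$, the contraction of $E_j$ remains negative when the coefficients of $E_{j+1},\dots,E_r$ are lowered to any values in $[1-1/m_*,1]$.

We choose multiplicities $m(E_j)\geq m_*$ by descending induction. Given those for $E_{j+1},\dots,E_r$, set
\[
\Delta_j=\Delta+\sum_{l>j}(1-1/m(E_l))E_l,
\]
using strict transforms. On the model where $E_j$ is contracted, the boundary $E_j+\Delta_j$ is plt \cite[5.51]{KM}. The Lemma provides an integer $k$, and we let $m(E_j)\geq m_*$ be a multiple of it.

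Now $K_{Y_0}+\Delta_0$ is not pseudoeffective, since its pushforward is not, so $(Y_0,\Delta_0)$ is covered. This property is preserved by flips, and the Lemma carries it from $\Delta_{j-1}$ to $\Delta_j$ across the contraction of $E_j$. Hence $(X,\Delta)$ is covered. For $n=1$ there are no $E_j$, and the Lemma is not needed.

For (ii), we use the chain argument of Campana and of Koll\'ar, Miyaoka, and Mori \cite[IV.4]{Ko1}. Let $\mathcal H_\lambda$ be the components of the space of free maps to the orbifold of the pair, constant maps included. Let $R_\lambda\subset X\times X$ be the closure of the set of pairs $(f(0),f(\infty))$, $f\in\mathcal H_\lambda$. Each $R_\lambda$ is irreducible and symmetric and contains the diagonal. Let $R_*=R_\lambda$ have maximal dimension. We must show that $R_*=X\times X$.

For any index $\mu$, consider a component of the space of $(f,g)\in\mathcal H_\lambda\times\mathcal H_\mu$ joined at $f(\infty)=g(0)$. By (F2), it dominates both factors. By (F3) and countability, its pairs $(f(0),g(\infty))$ lie in a single $R_\nu$. Reparametrizing $g$ or $f$ so that the two marked points on it come together, we see that $R_\nu$ contains $R_*$ and $R_\mu$. Hence $R_\nu=R_*$.

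Thus $R_*$ contains every $R_\mu$. Taking $\mu=\lambda$, we also see that the fibres of $R_*$ over $z$ and $z'$ coincide for general $(z,z')\in R_*$. Suppose $R_*\neq X\times X$. Sending a point to its fibre gives a rational map to a Chow variety, and this map is nonconstant because each fibre contains its point. So there is a nonconstant rational function on $X$ that is constant on a general member of every $\mathcal H_\mu$. By (F2), these members avoid its set of indeterminacy, and hence its polar divisor $M\neq0$.

We get a contradiction by finding a free curve that has positive degree on $M$. Choose a general $\Gamma\sim_\Q-(K_X+\Delta)$ such that $\Delta+\Gamma$ is a klt boundary. A small $\Q$-factorialization of $X$ is a Mori dream space \cite[1.3.2, 1.4.3]{BCHM}. A minimal model program for $-M$ therefore gives a birational contraction $X\dashrightarrow X'$ and a Mori fibre space $X'\to S$ on which the transform $M'$ is relatively ample. Since $K_X+\Delta+\Gamma\sim_\Q0$, the pair $(X',\Delta')$ is klt and $-(K_{X'}+\Delta')\sim_\Q\Gamma'$. This divisor is big, and hence relatively ample.

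By (i), a general fibre, with the restriction of $\Delta'$, is covered. By (F2), its curves may be chosen in $X'^\circ$ and in the open set that embeds in $X$, since the complements have codimension at least $2$. They give $\Delta$-rational curves that sweep out a dense subset of $X$ and have positive degree on $M$. By (F1), some of them are free.
\end{proof}

To prove the Lemma, we attach a curve in $E$ at each point where a given curve meets $E$. We deform the result to a disc that avoids $E$, and close the disc by Proposition 1.

\begin{proof}[Proof of the Lemma]
We first construct an orbifold containing most of $E$. Outside codimension $3$, the variety $Y$ has quotient singularities \cite[9.3]{GKKP}. There it is the coarse space of an orbifold that is isomorphic to it in codimension $1$ \cite[2.8]{V}, and $E+\Delta$ remains plt on this orbifold. The coefficients of $\Delta$ are at least $1/2$. So by adjunction, at a general point of any divisor in $E$, the preimage of $E$ is smooth and is met by at most one branch of $\Delta$, transversally.

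We may therefore remove a closed set $Z$, of codimension at least $2$ in $Y$ and meeting $E$ in codimension at least $2$ in $E$, and take roots of the components of $\Delta$. This gives an orbifold $\cY$ with a smooth divisor $\cE$ over $E\setminus Z$, such that $\cY\setminus\cE$ is an open part of the orbifold of $(Y,\Delta)$. The divisor $\cE$ is itself an orbifold. After enlarging $Z$, it is obtained from $E\setminus Z$ by taking roots of smooth divisors. Since $K_\cY+\cE$ is the pullback of $K_Y+E+\Delta$, the orders of these roots are the multiplicities of the different $\Delta_E$. By adjunction \cite[4.1]{Ko2}, $(E,\Delta_E)$ is a klt pair with $K_E+\Delta_E=(K_Y+E+\Delta)|E$.

A component of a general fibre of $c|E$, with the restriction of $\Delta_E$, is a klt pair of dimension less than $n$ with $-(K+\Delta)$ ample. By hypothesis it is covered, and by (F2) its curves may be chosen to avoid $Z$. By (F1), we get a family of free maps $\PP^1\to\cE$ that are contracted by $c$ and pass through every point of a dense open set $E_0\subset E\setminus Z$. We take $E_0$ to consist of smooth points of $Y$ outside $\Supp\Delta$. The degree of $\OO(\cE)$ on these maps is a negative integer, which we define to be $-k$.

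Now suppose $(Y,\Delta+(1-1/m)E)$ is covered and $k$ divides $m$. Let $\K$ be an algebraic closure of $\C(Y)$. By (F2), there is a curve $f:\PP^1\to\cY$ over $\K$ that sends $0$ to the generic point, meets $\cE$ only over $E_0$, and has
\[
f^*\cE=\sum k_\nu a_\nu
\]
with each $k_\nu$ divisible by $k$. Choose the coordinate so that $f(\infty)$ lies outside $E\cup\Supp\Delta$. Using covers of the maps just found, choose free maps $b_\nu:\PP^1\to\cE$ through $f(a_\nu)$, contracted by $c$, on which $\OO(\cE)$ has degree $-k_\nu$.

Let $S$ be the blow-up of $\A^1\times\operatorname{Spec}\K[[t]]$ at the points $(a_\nu,0)$, with exceptional curves $B_\nu$. Its special fibre $S_0$ is the affine line with the $B_\nu$ attached. The maps $f$ and $b_\nu$ define a map $\psi_0:S_0\to\cY$. Set $\Sigma=\sum k_\nu B_\nu$. There is an isomorphism $\psi_0^*\OO(\cE)\cong\OO(\Sigma)|S_0$ that matches the canonical sections. Indeed, on the affine line the two sections have the same divisor. On $B_\nu$, both sections vanish and both bundles have degree $-k_\nu$, and we may scale an isomorphism between them to match at the node.

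We extend $\psi_0$ and this isomorphism modulo successive powers of $t$. This is a logarithmic lifting problem in the sense of Kato \cite{Ka}. The divisor $\cE$ defines a smooth morphism $\cY\to[\A^1/\mathbb G_m]$ with relative tangent bundle $T_\cY(-\log\cE)$, and we are lifting the map $S\to[\A^1/\mathbb G_m]$ defined by $\Sigma$. The obstructions therefore lie in $H^1(S_0,\psi_0^*T_\cY(-\log\cE))$. Since $\A^1$ is affine, this group is the sum of the corresponding groups on the $B_\nu$. Those vanish, because $T_\cY(-\log\cE)|\cE$ is an extension of $T_\cE$ by the trivial line bundle and $b_\nu$ is free. So we obtain a map $\psi:\widehat S\to\cY$ from the $t$-adic completion of $S$, with $\psi^*\cE=\Sigma$.

Embed $Y^+$ in $\PP^N$ and compose $\psi$ with the map to $Y^+$. The pullback of $\OO(1)$ is trivial on $S_0$, since the $B_\nu$ are contracted. As $H^0(S_0,\OO)=\K[y]$ and $H^1(S_0,\OO)=0$, the pullback is trivial on $\widehat S$, and the ring of functions on $\widehat S$ is $\K[y][[t]]$. Hence the composite is given by a disc $F$ whose reduction represents $c\circ f$ on $\A^1$.

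Give $Y^+$ the boundary consisting of the components of $c_*\Delta$ with their multiplicities, and the complement of $(Y^+)^\circ$ with multiplicity $\infty$. Each point of the closed unit disc specializes to a point $s\in S_0$. On $\operatorname{Spec}\widehat\OO_{S,s}$, the map $\psi$ sends the set $t\neq0$ into $\cY\setminus\cE$, because $\Sigma$ is supported in $t=0$. Since $c$ is an isomorphism outside $E$, this is an open part of the orbifold of $(Y^+,c_*\Delta)$. So $F$ is admissible. Its reduction is nonconstant, sends $0$ to the generic point, and sends $\infty$ outside the boundary. Proposition 1 now gives a $c_*\Delta$-rational curve through a general point of $Y^+$.
\end{proof}

\end{document}
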